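\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\bE{\mathbf{E}}
\def\cK{\mathcal{K}}\def\cX{\mathcal{X}}\def\cG{\mathcal{G}}
\def\bA{\mathbf{A}}\def\bB{\mathbf{B}}\def\bF{\mathbf{F}}\def\bN{\mathbf{N}}\def\bR{\mathbf{R}}
\def\Tr{\mathop{\rm Tr}}\def\Av{\mathop{\rm Av}\nolimits}\def\Re{\mathop{\rm Re}}
\def\Lin{{\rm Lin}}\def\cost{{\rm cost}}\def\RiskOpt{{\rm RiskOpt}}
\def\s{{\rm s}}\def\a{{\rm a}}\def\la{\langle}\def\ra{\rangle}
\def\qed{\hfill$\square$\par\smallskip}

\title{On Minimax Estimation of Quantum Observables\\ via Designed Contrasts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the recovery of the expectations of $M$ given observables from $n$ calls to a unitary that prepares an unknown quantum state. We show that, for every family of observables and every $n$, the minimax error in the uniform norm is $\Delta_n/n$, where $\Delta_n$ is the largest normalized minor of the covariance matrix of the observables. The upper and lower bounds differ by a factor that is polylogarithmic in $Mn$ and independent of the dimension. Matching bounds were previously available only for particular families or in the worst case over families. The upper bound is attained by a polyhedral estimate whose contrasts are found by maximizing a determinant.
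\end{abstract}

\section{Introduction}
\subsection{Motivation}
The subject of this paper is the following estimation problem.
\begin{quote}\em
An unknown unitary $U$ maps a fixed unit vector $e_0\in\C^D$ to a state $\psi$. We are given Hermitian matrices (observables) $B_1,\dots,B_M$ and may call $U$ and $U^{-1}$ at most $n$ times. The goal is to recover the expectations $w_q=\la\psi,B_q\psi\ra$, $q\le M$, with the least possible error in the uniform norm.
\end{quote}
This is the readout problem of quantum simulation. For diagonal $B_q$ it is quantum Monte Carlo integration of $M$ functions at once.

Suppose that $\|B_q\|\le1$ and that the target accuracy is $\varepsilon$. A single observable takes $O(1/\varepsilon)$ calls \cite{BHMT}. For many observables there are two general methods. The first is gradient estimation \cite{Jordan,GAW}, applied to expectations in \cite{vA,CHJ,Huggins}. Huggins et al.\ \cite{Huggins} obtained the bound $\widetilde O(\sqrt M/\varepsilon)$, and van Apeldoorn, Cornelissen, Gily\'en and Nannicini \cite{ACGN} improved it to $\widetilde O(\|\sum_qB_q^2\|^{1/2}/\varepsilon)$; see \cite{WYY,KWMY} for refinements. The second is shadow tomography \cite{Aaronson}, which uses only copies of $\psi$. By recent work of Jeronimo, Huang and Liu \cite{JHL} (see also \cite{GPSTW}), $O(\varepsilon^{-2}\ln^2M)$ copies suffice in any dimension.

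The known lower bounds concern particular families, such as the rows of a Hadamard matrix \cite{vA,Huggins} or those arising in full tomography \cite{ACGN}. They do not tell how hard a \emph{given} family is, and the discussion in \cite{Huggins} leaves open whether the structure of the observables can be exploited for further speedup. In a different model, that of measurements on few copies at a time, Chen, Gong and Zhou \cite{CGZ} characterized the complexity of every family below a family-dependent accuracy threshold. We know of no such characterization for state-preparation access, even for commuting observables. Our aim is to give one that holds at all accuracies.

\medskip\noindent\textbf{Motivating example.} Let $B_q$ project onto the first $q$ basis vectors, $q\le D=2^k$, so that $w$ is a distribution function. The general bounds give $\widetilde O(\min[\sqrt D/\varepsilon,\varepsilon^{-2}])$ calls. But nothing forces us to measure the $B_q$ themselves. The squares of the projectors onto dyadic intervals sum to $(k+1)I$, and each $B_q$ is a sum of at most $k+1$ of these projectors. Measuring them instead takes only $\widetilde O(1/\varepsilon)$ calls. If intervals are replaced by half-planes on a fine grid, it is much less clear what to measure. We shall see that the optimal number of calls is then $\widetilde\Theta(\varepsilon^{-4/3})$.

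\subsection{Polyhedral estimate and the determinant bound}
For $S\subset\{1,\dots,M\}$ let $\Sigma_S(\psi)$ be the covariance matrix with entries $\Re\la B_q\psi,B_{q'}\psi\ra-w_qw_{q'}$, $q,q'\in S$. Put
\begin{equation}\label{Delta}
\Delta_n=\max_{|\psi|=1}\ \max_{1\le|S|\le n}\ \sqrt{|S|}\,\big[\det\Sigma_S(\psi)\big]^{1/(2|S|)}.
\end{equation}
Our main result, Theorem \ref{main}, states that the minimax error lies between $c\,\Delta_n/n$ and $C\ln^6(2Mn)\,\Delta_n/n$, with absolute constants $c,C>0$.

The upper bound is stated in terms of an estimate that Juditsky and Nemirovski \cite{JN} developed for linear inverse problems. Their \emph{polyhedral estimate} reads a list of linear forms of the signal, called contrasts, and returns a point of the signal set that fits the readings best in the uniform norm. The contrasts are design variables. They are chosen under an aggregated quadratic constraint, and random signs convert that constraint into bounds on individual forms. Several lists of contrasts can be merged into one estimate. We use the final fit and the view of contrasts as design variables, with the density matrix as the signal; our quadratic constraint, random signs and merging of lists resemble theirs.

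Here the fit is routine and the difficulty lies in the design. The set of pure states is not convex, and the contrasts we need depend on the unknown state. Our main tool is Proposition \ref{compress}, which extracts from one extremal vector a pair of subspaces that serves all states. We also draw on differential privacy, where factorization mechanisms are compared with determinant bounds in a similar spirit \cite{NTZ,ENU}.

Section \ref{sec:problem} sets up the problem, the estimate and two ways of reading contrasts. Section \ref{sec:I} treats contrasts fixed in advance and shows that they do not suffice. Section \ref{sec:II} gives the adaptive design and its near-optimality, and Section \ref{sec:ill} contains illustrations. Longer proofs are in the appendix.

\section{Problem of interest and generic polyhedral estimate}\label{sec:problem}
\subsection{The problem}
An \emph{$n$-call estimate} is a quantum algorithm that outputs $\widehat w\in\R^M$ after at most $n$ calls to $U$ or $U^{-1}$, possibly controlled. Operations that do not depend on $U$ are free, including measurements and classical control. For $\delta\in(0,1/4]$, its \emph{$\delta$-risk} is the least $r$ such that
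$$
{\rm Prob}\{\|\widehat w-w\|_\infty>r\}\le\delta\quad\hbox{for every }U.
$$
We write $\RiskOpt_\delta(n)$ for the infimum of the $\delta$-risk over all $n$-call estimates.

No normalization of the $B_q$ is assumed, so unequal accuracies are covered by rescaling. A mixed state given through a purification is covered by the observables $B_q\otimes I$.

Adding a multiple of $I$ to $B_q$ changes neither the risk nor (\ref{Delta}). The largest standard deviation of $B_q$ is half the width of its spectrum. We therefore assume that
\begin{equation}\label{shift}
\|B_q\|\le\Delta_1\quad\hbox{for all }q,
\end{equation}
and we exclude the trivial case $\Delta_1=0$.

\paragraph{Notation.} $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ the spectral norm and $\|\cdot\|_F$ the Frobenius norm. $P_V$ is the orthogonal projector onto $V$. The symbols $O(1)$ denote positive absolute constants, and $\widetilde O,\widetilde\Theta$ hide factors polylogarithmic in $M$, $n$ and $1/\varepsilon$.

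\subsection{Generic polyhedral estimate}
It helps to have access to forms that are linear in $\psi$. Let $\cK=\C\oplus\C^D$ and $\varphi=2^{-1/2}[1;\psi]\in\cK$. One controlled call prepares $\varphi$, once $\cK$ is identified with the subspace of $\C^2\otimes\C^D$ spanned by $|0\ra\otimes e_0$ and $|1\ra\otimes\C^D$. Write $\la G\ra=\la\varphi,G\varphi\ra$. For a Hermitian $B$ on $\C^D$ and $z\in\C^D$, set
$$
\overline B=\begin{bmatrix}0&0\\0&2B\end{bmatrix},\qquad
\Lin(z)=\begin{bmatrix}0&z^*\\z&0\end{bmatrix}.
$$
Then $\la\overline B\ra=\la\psi,B\psi\ra$, $\la\Lin(z)\ra=\Re\la z,\psi\ra$ and $\|\Lin(z)\|=|z|$.

The signal is $x=\varphi\varphi^*$, and the signal set $\cX$ is the convex hull of all such matrices. Let $\cG$ be a finite list of Hermitian operators on $\cK$ (\emph{contrasts}), each with a real \emph{reading} $\omega_G$. The polyhedral estimate is
\begin{equation}\label{poly}
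\widehat x\in\mathop{\rm Argmin}_{u\in\cX}\ \max_{G\in\cG}|\omega_G-\Tr(Gu)|,\qquad
\widehat w_q=\Tr(\overline B_q\widehat x).
\end{equation}
Its risk is bounded as in \cite[Proposition 2.1]{JN}.

\begin{proposition}\label{generic}
If $|\omega_G-\la G\ra|\le r$ for all $G\in\cG$, then
$$
\|\widehat w-w\|_\infty\le\max\Big\{\max_q|\Tr(\overline B_qv)|:\ v\in\cX-\cX,\ |\Tr(Gv)|\le2r\ \ \forall G\in\cG\Big\}.
$$
The right hand side is at most $6r$ if each $\overline B_q$ is a sum of three contrasts.
\end{proposition}
\textbf{Proof.} The objective in (\ref{poly}) is at most $r$ at $x$, hence also at $\widehat x$. So $v=\widehat x-x$ is feasible in the maximum. The last claim is the triangle inequality. \qed

\medskip\noindent\textbf{What is ahead.} We must find out which contrasts can be read accurately, and then write every $\overline B_q$ as a sum of such contrasts.

\subsection{Two observation schemes}
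Let $m\ge2$ be an integer and $\delta'\in(0,1/4]$.

\paragraph{Coherent case.} The first scheme is a variant of the gradient method of \cite{ACGN}. We need a version with independent symmetric errors and no dependence on $D$.

\begin{proposition}\label{coherent}
Let $H_1,\dots,H_J$ be Hermitian operators on $\cK$ with $\sum_jH_j^2\preceq I$, and let $h_j=\la H_j\ra$. With $O(1)\,m\ln^{3/2}(mJ/\delta')$ calls one can produce a vector $\widehat h$ whose law is within total variation distance $\delta'$ of that of $h+\xi$. Here $\xi$ has independent symmetric entries with $|\xi_j|\le1/m$.
\end{proposition}
For such $\xi$ and any fixed $a\in\R^J$, Hoeffding's inequality gives
\begin{equation}\label{hoeff}
{\rm Prob}\big\{|a^T\xi|>\vartheta|a|/m\big\}\le\delta',\qquad\vartheta=\sqrt{2\ln(2/\delta')}.
\end{equation}
Thus the contrasts $\sum_ja_jH_j$ are read as in the sub-Gaussian case of \cite{JN}.

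\paragraph{Sampling case.} The second scheme reads contrasts with a small second moment and also certifies that this moment is small. It rests on the following theorem of \cite[Theorem 1.1]{JHL}.
\begin{quote}\em
Let $0\preceq E_1,\dots,E_N\preceq I$, $N\ge2$, act on any finite-dimensional space. There is a measurement on $O(1)\,\epsilon^{-2}\ln N\ln(N/\delta')$ copies of an unknown state $\rho$ that estimates all $\Tr(E_i\rho)$ within $\epsilon$, with probability at least $1-\delta'$.
\end{quote}

\begin{proposition}\label{sampling}
Let $K>0$, and let $R_q,Y_q$ be at most $M$ pairs of Hermitian operators on $\cK$ with $R_q^2\preceq Y_q\preceq K^2I$. With $O(1)\,m\ln^2(Mm/\delta')$ calls one can \emph{accept} some indices $q$ and produce readings $\widehat r_q$ such that, with probability at least $1-\delta'$:
\begin{itemize}
\item[(a)] every $q$ with $\la Y_q\ra\le K^2/m$ is accepted;
\item[(b)] every accepted $q$ satisfies $\la Y_q\ra\le40K^2/m$ and $|\widehat r_q-\la R_q\ra|\le21K/m$.
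\end{itemize}
\end{proposition}
The two propositions are proved in Sections \ref{app:coh} and \ref{app:samp}.

\section{Contrast design, I. Fixed contrasts}\label{sec:I}
From now on $m=2^L$ with $L\ge1$, and $\Delta=\Delta_m$. We fix a nonempty set $Q\subset\{1,\dots,M\}$ and write $\Av$ for the average over $q\in Q$. The design will be good on average over $Q$. Accuracy for all indices will come from repeating it on those left over.

\subsection{The cost of a family}
For a family $\bA=(A_q)_{q\in Q}$ of Hermitian operators, define two norms:
$$
\|\bA\|_\s=\|\Av A_q^2\|^{1/2}=\max_{|z|=1}\big(\Av|A_qz|^2\big)^{1/2},\qquad
\|\bA\|_\a=\big(\Av\|A_q\|^2\big)^{1/2}.
$$
Clearly $\|\bA\|_\s\le\|\bA\|_\a$. An orthogonal projector $P$ on $\R^Q$ acts on families by $(P\bA)_q=\sum_{q'}P_{qq'}A_{q'}$. We have
$$
\sum_q(P\bA)_q^2+\sum_q((I-P)\bA)_q^2=\sum_qA_q^2,
$$
so $\|P\bA\|_\s\le\|\bA\|_\s$.

We write $\cost(\bA)\le\Gamma$ if there are real vectors $a_q$ and Hermitian $H_j,R_q$ with
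\begin{equation}\label{cost}
\begin{gathered}
A_q=\sum_{j=1}^Ja_{qj}H_j+R_q,\qquad\sum_jH_j^2\preceq I,\\
\Av|a_q|^2\le\Gamma^2,\qquad\|\bR\|_\s\le\Gamma/\sqrt m,\qquad\|\bR\|_\a\le\Gamma.
\end{gathered}
\end{equation}
The $H_j$ are meant for the coherent scheme and the $R_q$ for the sampling scheme. Passing to an orthonormal basis of the span of the $a_q$, we may assume $J\le M$.

Call a real-linear map $\R^Q\to\C^D=\R^{2D}$ \emph{$\gamma$-regular} if its singular values $s_1\ge s_2\ge\dots$ satisfy
$$
\sum_is_i^2\le\gamma^2,\qquad\sum_{i>j}s_i^2\le\gamma^2/j\quad(1\le j\le m).
$$

\begin{lemma}\label{calculus}
{\rm(i)} If $\cost(\bA)\le\Gamma$ and $\cost(\bA')\le\Gamma'$, then $\cost(\bA+\bA')\le\Gamma+\Gamma'$.

{\rm(ii)} If $\bA=P_V\bA$ and $\dim V\le k$, then both $\cost(\bA)$ and $\|\bA\|_\a$ are at most $\sqrt k\,\|\bA\|_\s$.

{\rm(iii)} If the matrix $Z=|Q|^{-1/2}[z_q]_{q\in Q}$ with columns in $\C^D$ is $\gamma$-regular, then the family $(\Lin(z_q))_{q\in Q}$ has cost at most $4L\gamma$.
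\end{lemma}
For the proof, see Section \ref{app:calc}.

\subsection{What the determinants provide}
For $z\in\C^D$ consider the $D\times|Q|$ matrix
$$
T(z)=|Q|^{-1/2}[B_qz]_{q\in Q}.
$$
It depends complex-linearly on $z$.

\begin{proposition}\label{tails}
For every $z$, the matrix $T(z)$ is $|z|\Delta$-regular.
\end{proposition}
\textbf{Proof.} Let $|z|=1$. By (\ref{shift}), $\|T(z)\|_F\le\Delta$. Fix $j\le\min[m,|Q|]$. Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $\Sigma_Q(z)/|Q|$, and let $\tau=\sum_{i\ge j}\lambda_i$. Deleting at most $j-1$ eigenvalues leaves a sum of at least $\tau$. Therefore
$$
\tau^j\le\sum_{i_1,\dots,i_j\ {\rm distinct}}\lambda_{i_1}\cdots\lambda_{i_j}
=\frac{j!}{|Q|^j}\sum_{S\subset Q,\,|S|=j}\det\Sigma_S(z)\le\Big(\frac{\Delta^2}{j}\Big)^j.
$$
Let $V\subset\R^Q$ be spanned by the first $j-1$ eigenvectors and the vector $(\la z,B_qz\ra)_{q\in Q}$. For real $u\perp V$ we have $|T(z)u|^2=u^T\Sigma_Q(z)u/|Q|$. Hence $\|T(z)(I-P_V)\|_F^2\le\tau\le\Delta^2/j$, while $\dim V\le j$. \qed

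\paragraph{Discussion.} One might hope that the family $\bB=(B_q)_{q\in Q}$ itself has cost close to $\Delta$. This is false. Let the $B_q$ be all $M=D^2-1$ nontrivial Pauli matrices, which are orthonormal for the inner product $\Tr(AB)/D$. Pair the first identity in (\ref{cost}) with $B_q$ and average. The Cauchy--Schwarz and Bessel inequalities give $1\le\Gamma/\sqrt M+\Gamma/\sqrt m$. So for $m\ge M$ the cost is at least of order $D$, whereas $\Delta\le\sqrt{2D}$ (Section \ref{sec:ill}). Contrasts fixed in advance work equally well for mixed states, and so they cannot profit from the purity of $\psi$.

\section{Contrast design, II. Adaptive contrasts}\label{sec:II}
\subsection{Outline}
We shall find small subspaces $V\subset\R^Q$ and $W\subset\C^D$ outside of which the family $\bB$ is small. The part of $\bB$ along $V$ is cheap by Lemma \ref{calculus}(ii). The part involving $W$ is bilinear in $P_W\psi$ and $\psi$. Replacing $P_W\psi$ by a pilot estimate makes it linear in $\psi$, and then it is cheap by Lemma \ref{calculus}(iii). We do this at all dyadic scales.

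\subsection{Subspaces that serve all states}
Flanders \cite{Flanders} showed that, in suitable bases, all matrices of a linear space of matrices of rank at most $j$ vanish outside $j$ rows and $j$ columns. His argument perturbs a matrix of maximal rank. We need a quantitative version, and we get it by replacing the rank with a log-determinant.

\begin{proposition}\label{compress}
For $1\le j\le m$ there are a real subspace $V\subset\R^Q$ and a complex subspace $W\subset\C^D$, with $\dim V\le8j$ and $\dim W\le4j$, such that
$$
\|(I-P_W)\,T(z)\,(I-P_V)\|_F^2\le\frac{8\Delta^2}{j}|z|^2\qquad\forall z\in\C^D.
$$
\end{proposition}
\textbf{Proof.} Let $\kappa=2\Delta^2/j$. The function
$$
f(z)=\ln\det\big(I+T(z)^*T(z)\big)-\kappa|z|^2
$$
tends to $-\infty$ at infinity, so it has a maximizer $z_*$. Let $X=T(z_*)$, let $\sigma_i$ be its singular values as a complex matrix, and put $d=\sum_i\sigma_i^2/(1+\sigma_i^2)$.

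Differentiating $f(tz_*)$ at $t=1$ gives $d=\kappa|z_*|^2$. By Proposition \ref{tails}, the squared Frobenius distance from $X$ to the matrices of rank at most $j$ is at most $|z_*|^2\Delta^2/j=d/2$. Hence $d\le j+d/2$, that is, $d\le2j$. It follows that at most $4j$ of the $\sigma_i$ exceed $1$.

Let $W$ be the span of the left singular vectors belonging to these $\sigma_i$. Let $V$ be the span of the real and imaginary parts of the corresponding right singular vectors. Then
\begin{equation}\label{soft}
(I+XX^*)^{-1}\succeq\tfrac12(I-P_W),\qquad(I+X^*X)^{-1}\succeq\tfrac12(I-P_V).
\end{equation}

Now fix $z$ and put $Y=T(z)$. The function $\C\ni t\mapsto f(z_*+tz)$ is maximal at $0$, so its derivative $\partial_t\partial_{\bar t}$ at $0$ is nonpositive. With $G=I+X^*X$, this derivative equals
$$
\Tr(G^{-1}Y^*Y)-\Tr(G^{-1}Y^*XG^{-1}X^*Y)-\kappa|z|^2.
$$
Since $I-XG^{-1}X^*=(I+XX^*)^{-1}$, we obtain
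$$
\Tr\big[(I+X^*X)^{-1}Y^*(I+XX^*)^{-1}Y\big]\le\kappa|z|^2.
$$
By (\ref{soft}), the left hand side is at least $\frac14\|(I-P_W)Y(I-P_V)\|_F^2$. \qed

\subsection{Specifying contrasts}\label{sec:spec}
\paragraph{Scales.} Let $V_0=\{0\}$ and $W_0=\{0\}$. For $1\le l\le L$, let $V_l$ and $W_l$ be the sums of the subspaces given by Proposition \ref{compress} for $j=2,4,\dots,2^l$. Both sequences are nested, with $\dim V_l\le16\cdot2^l$ and $\dim W_l\le8\cdot2^l$. Put
$$
\Pi_l=I-P_{W_l},\qquad\bB^l=(I-P_{V_l})(\Pi_lB_q\Pi_l)_{q\in Q}.
$$
Then $\bB^0=\bB$. By Proposition \ref{compress}, and by (\ref{shift}) when $l=0$,
\begin{equation}\label{levels}
\|\bB^l\|_\s^2=\max_{|z|=1}\|\Pi_lT(\Pi_lz)(I-P_{V_l})\|_F^2\le8\Delta^22^{-l}.
\end{equation}
For $0\le l<L$ define
$$
\bF^l=P_{V_{l+1}}\bB^l,\qquad\bN^l=\bB^l-\bF^l,\qquad E_l=I+\Pi_{l+1},\qquad p_l=P_{W_{l+1}}\psi.
$$
Nestedness gives $B_q^{l+1}=\Pi_{l+1}N_q^l\Pi_{l+1}$. Expanding $\psi=p_l+\Pi_{l+1}\psi$ shows that
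$$
\la\psi,N_q^l\psi\ra-\la\psi,B_q^{l+1}\psi\ra=\Re\la p_l,N_q^lE_l\psi\ra.
$$
Summing over $l$, we arrive at
\begin{equation}\label{split}
w_q=\sum_{l<L}\la\psi,F_q^l\psi\ra+\la\psi,B_q^L\psi\ra+\sum_{l<L}\Re\la p_l,N_q^lE_l\psi\ra.
\end{equation}

\paragraph{Pilot estimates.} Let $f_1,\dots,f_{k_l}$ be an orthonormal basis of $W_{l+1}$ viewed as a real space. Then $k_l\le32\cdot2^l\le16m$. Apply Proposition \ref{coherent} to the operators $\Lin(f_i)/\sqrt{k_l}$, and set $\widehat p_l=\sqrt{k_l}\sum_i\widehat h_if_i$. If $k_l=0$, set $\widehat p_l=0$.

We say that the readings are \emph{ideal} if each use of Proposition \ref{coherent} returns exactly $h+\xi$, with fresh noise $\xi$. In that case
\begin{equation}\label{pilot}
\widehat p_l-p_l=\sqrt{k_l}\sum_i\xi_i^lf_i,\qquad|\widehat p_l|\le1+k_l/m\le17.
\end{equation}
Define
$$
A_q=\sum_{l<L}\overline{F_q^l}+\overline{B_q^L}+\sum_{l<L}\Lin(E_lN_q^l\widehat p_l),\qquad
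Z_q=\sum_{l<L}\frac{k_l}{m}E_l(N_q^l)^2E_l\succeq0.
$$

\begin{proposition}\label{design}
Let $\Gamma=210L^2\Delta$ and let the readings be ideal. Then:
\begin{itemize}
\item[(a)] $\cost(\bA)\le\Gamma$;
\item[(b)] $\Av Z_q\preceq(\Gamma^2/m)I$ and $\Av\|Z_q\|\le\Gamma^2$;
\item[(c)] for each $q\in Q$, with probability at least $1-\delta'$,
$$
|\la A_q\ra-w_q|\le\vartheta\big(\la\overline Z_q\ra/m\big)^{1/2}.
$$
\end{itemize}
\end{proposition}
\textbf{Proof.} By (\ref{levels}) and Lemma \ref{calculus}(ii), both $\cost(\bF^l)$ and $\|\bF^l\|_\a$ are at most $16\Delta$. Hence
$$
\|\bB^{l+1}\|_\a\le\|\bN^l\|_\a\le\|\bB^l\|_\a+16\Delta.
$$
Since $\|\bB^0\|_\a\le\Delta$, all these norms are at most $17L\Delta$.

(a) Taking $\bR=\bB^L$ in (\ref{cost}) and using (\ref{levels}) gives $\cost(\bB^L)\le17L\Delta$. The map $B\mapsto\overline B$ at most doubles costs. Next,
$$
|Q|^{-1/2}[E_lN_q^l\widehat p_l]_{q\in Q}=E_l\Pi_l\,T(\Pi_l\widehat p_l)\,(I-P_{V_{l+1}}).
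$$
As $\|E_l\|\le2$, the singular values of this real-linear map are at most twice those of $T(\Pi_l\widehat p_l)$. It is therefore $34\Delta$-regular, by Proposition \ref{tails} and (\ref{pilot}). Lemma \ref{calculus}(i) and (iii) now give
$$
\cost(\bA)\le32L\Delta+34L\Delta+136L^2\Delta\le\Gamma.
$$

(b) We have $\|\bN^l\|_\s^2\le8\Delta^22^{-l}$ and $k_l\le32\cdot2^l$, so $\Av Z_q\preceq(1024L\Delta^2/m)I$. Also $\sum_lk_l\le32m$, so $\Av\|Z_q\|\le128(17L\Delta)^2\le\Gamma^2$.

(c) By (\ref{split}) and (\ref{pilot}),
$$
\la A_q\ra-w_q=\sum_{l,i}\xi_i^l\sqrt{k_l}\,\Re\la f_i,N_q^lE_l\psi\ra.
$$
The coefficients of the $\xi_i^l$ do not depend on the noise. Their squares sum to at most $\sum_lk_l|N_q^lE_l\psi|^2=m\la\overline Z_q\ra$. It remains to apply (\ref{hoeff}). \qed

\subsection{Putting things together}
Let $K=4\Gamma$ and $\delta'=\delta/(3M^2m)$. Start with $Q=\{1,\dots,M\}$ and an empty list $\cG$. While $Q\ne\emptyset$, and for at most $\lfloor\log_2M\rfloor+1$ rounds, do the following.\footnote{Choices that depend on earlier outcomes are understood to be Borel. If step 1 or the whole procedure cannot be completed, we output $0$.}
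\begin{enumerate}
\item Build $A_q$ and $Z_q$ as in Section \ref{sec:spec}, and find a representation (\ref{cost}) of $\bA$ with $J\le M$. Put $Y_q=R_q^2+\overline Z_q$.
\item Apply Proposition \ref{coherent} to $H_1,\dots,H_J$, obtaining $\widehat h$.
\item Apply Proposition \ref{sampling} to the pairs $R_q,Y_q$ for which $|a_q|\le K$ and $\|Y_q\|\le K^2$.
\item Remove each accepted $q$ from $Q$. For each such $q$, add to $\cG$ three contrasts with the following readings:
$$
\sum_ja_{qj}H_j\ \hbox{ with }\ a_q^T\widehat h,\qquad R_q\ \hbox{ with }\ \widehat r_q,\qquad\overline B_q-A_q\ \hbox{ with }\ 0.
$$
\end{enumerate}
At the end, return the polyhedral estimate (\ref{poly}).

\begin{proposition}\label{upper}
Let $\Lambda\ge\ln(2Mm/\delta)$. The procedure makes at most $O(1)\,m\Lambda^{7/2}$ calls, and its $\delta$-risk is at most $O(1)\,\Lambda^{5/2}\Delta_m/m$.
\end{proposition}
\textbf{Proof.} A round uses Proposition \ref{coherent} at most $L+1$ times, always with $J\le\max[M,16m]$, and it uses Proposition \ref{sampling} once. This takes $O(1)\,m\Lambda^{5/2}$ calls, and there are at most $O(1)\Lambda$ rounds.

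Treating the readings as ideal changes probabilities by at most $\delta'$ per use of Proposition \ref{coherent}. In each round we require three things: the conclusions of Proposition \ref{sampling}; the bound of Proposition \ref{design}(c) for all $q\in Q$; and $|a_q^T(\widehat h-h)|\le\vartheta|a_q|/m$ for all $q\in Q$. There are at most $M$ rounds and $L+1\le m$, so the total probability of failure is at most $M(m+1+2M)\delta'\le\delta$. Assume that nothing fails.

By (\ref{cost}) and Proposition \ref{design},
$$
\Av\big(|a_q|^2+\|Y_q\|+m\la Y_q\ra\big)\le\Gamma^2+3\Gamma^2+2\Gamma^2.
$$
So for at least half of the indices in $Q$ the expression in parentheses is at most $12\Gamma^2\le K^2$. These indices enter step 3 and are accepted. Hence $Q$ is exhausted within the allotted rounds.

Every accepted $q$ has $|a_q|\le K$ and $\la\overline Z_q\ra\le\la Y_q\ra\le40K^2/m$. Its three readings therefore have errors at most $\vartheta K/m$, $21K/m$ and $\sqrt{40}\,\vartheta K/m$. Its three contrasts sum to $\overline B_q$. Since $\vartheta K\le O(1)\Lambda^{5/2}\Delta$, Proposition \ref{generic} completes the proof. \qed

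\subsection{Near-optimality}
\begin{proposition}\label{lower}
For all $n\ge1$ and $\delta\le1/4$ we have $\RiskOpt_\delta(n)\ge10^{-8}\Delta_n/n$.
\end{proposition}
For the proof, see Section \ref{app:low}. We can now state the main result.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that, for every $D$, every family $B_1,\dots,B_M$, every $n\ge1$ and every $\delta\in(0,1/4]$,
$$
c\,\frac{\Delta_n}{n}\le\RiskOpt_\delta(n)\le C\ln^6\!\Big(\frac{2Mn}{\delta}\Big)\frac{\Delta_n}{n}.
$$
Moreover, let $0<\varepsilon<\Delta_1$ and $n_\varepsilon=\min\{n\ge1:\Delta_n\le\varepsilon n\}$. The least number of calls that achieves accuracy $\varepsilon$ with probability $3/4$ lies between $c\,n_\varepsilon$ and $C\,n_\varepsilon\ln^{12}(2Mn_\varepsilon)$.
\end{theorem}
\textbf{Proof.} The lower bound is Proposition \ref{lower}. For the upper bound let $\Lambda=\ln(2Mn/\delta)$. Take the largest power of two $m\le n$ for which the call count in Proposition \ref{upper} is at most $n$, and use $\Delta_m\le\Delta_n$. If there is no such $m\ge2$, then $n\le O(1)\Lambda^{7/2}$, and by (\ref{shift}) the estimate $\widehat w=0$ suffices.

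For the second claim, let $\Sigma\succ0$ have order $s\ge2$. Hadamard's inequality for $\Sigma^{-1}$ shows that some principal minor of $\Sigma$ of order $s-1$ is at least $(\det\Sigma)^{(s-1)/s}$. Hence $\Delta_n/\sqrt n$ is nonincreasing. Multiplying $n$ by $t^2$, with $t$ a positive integer, thus divides $\Delta_n/n$ by at least $t$. Take $t=\lceil10^8\rceil$ for the lower bound and $t=\lceil O(1)\ln^6(2Mn_\varepsilon)\rceil$ for the upper bound. Zero calls do not suffice, because $\varepsilon<\Delta_1$. \qed

\paragraph{Discussion.} Hadamard's inequality and the inequality of arithmetic and geometric means give
\begin{equation}\label{had}
\Delta_n^2\le\max_{|S|\le n}\Big\|\sum_{q\in S}B_q^2\Big\|.
\end{equation}
So, up to logarithmic factors, the theorem contains the general upper bounds quoted in the introduction. It concerns the number of calls only. We make no claim about gate complexity or about the efficient computation of $\Delta_n$, and we have not optimized the powers of the logarithm.

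\section{Illustrations}\label{sec:ill}
\paragraph{Diagonal case.} Let $B_q$ be diagonal, with the $q$-th row of a zero-one matrix $\mathsf A$ on its diagonal. We are then estimating the probabilities of $M$ events under the distribution $\pi_t=|\psi_t|^2$. Assume that $\mathsf A$ has a zero column, that is, a dummy outcome. Let $\det_n\mathsf A$ be the maximum of $|\det\mathsf A_{S,S'}|^{1/s}$ over all square submatrices of order $s\le n$.

For $|S|=s$, the Cauchy--Binet formula gives
$$
\det\Sigma_S=\sum_{|S'|=s+1}\Big(\prod_{t\in S'}\pi_t\Big)\big(\det[\mathbf 1^T;\mathsf A_{S,S'}]\big)^2.
$$
The products sum to at most $1/(s+1)!$, and each determinant is at most $(s+1)(\det_n\mathsf A)^s$ in absolute value. In the other direction, take $\pi$ uniform on the zero column and the columns of an extremal submatrix. These two observations yield
$$
\tfrac12{\det}_n\mathsf A\le\Delta_n\le3\,{\det}_n\mathsf A.
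$$

Let ${\rm disc}_n\mathsf A$ be the largest value of $\min_{\chi\in\{\pm1\}^{S'}}\|\sum_{t\in S'}\chi_t\mathsf A_{\cdot t}\|_\infty$ over sets $S'$ of at most $n$ columns. By Lov\'asz, Spencer and Vesztergombi \cite{LSV}, $\det_n\mathsf A\le2\,{\rm disc}_n\mathsf A$. By Matou\v sek \cite{Mat13}, ${\rm disc}_n\mathsf A\le O(1)\ln^{3/2}(2Mn)\det_n\mathsf A$. Hence
$$
\RiskOpt_{1/4}(n)=\widetilde\Theta\big({\rm disc}_n\mathsf A/n\big).
$$
In words, $n$ quantum calls are as accurate as the best signing of $n$ points.

For example, take all half-spaces on the grid $\{1,\dots,N\}^d$, with $d\ge2$ fixed. For $n\le N^d$, ${\rm disc}_n$ is of order $n^{1/2-1/(2d)}$ \cite{Alexander,Mat95}. So for $N^{-(d+1)/2}\le\varepsilon<1/2$ the optimal number of calls is
$$
\widetilde\Theta\big(\varepsilon^{-2d/(d+1)}\big).
$$
On a fine grid, the general bounds of the introduction give only $\widetilde O(\varepsilon^{-2})$.

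\paragraph{Pauli observables.} Take any $M$ distinct nontrivial Pauli matrices and a mixed state given by a purification. At the maximally mixed state $\Sigma_S=I$, so together with (\ref{had}) we get $\Delta_n^2=\min[n,M]$. Thus \emph{every} such set needs $\widetilde\Theta(\min[\sqrt M/\varepsilon,\varepsilon^{-2}])$ calls, whatever its commutation pattern.

For pure states the answer differs. Take all nontrivial Pauli matrices on $\C^D$. The vectors $(B_q-w_q)\psi$ lie in $\psi^\perp$, which has real dimension $2D-2$, and they have length at most $1$. When $\psi$ is a basis vector, $2D-2$ of them are orthonormal over $\R$. So $\Delta_n^2=\min[n,2D-2]$, and the complexity is $\widetilde\Theta(\min[\sqrt D/\varepsilon,\varepsilon^{-2}])$.

\paragraph{Fermionic reduced density matrices.} Consider states of $\eta$ fermions in $N$ modes, and fix $k\le\min[\eta,N-\eta]$. For $k$-element sets of modes $S,S'$, let $E_{SS'}$ annihilate the modes of $S'$ and then create those of $S$. The observables are $E_{SS'}+E_{SS'}^*$ and $i(E_{SS'}-E_{SS'}^*)$. Put $\mu=\binom\eta k\binom{N-\eta}k$.

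Applied to an occupation basis state, the operators that move $k$ particles to empty modes give $\mu$ orthonormal vectors orthogonal to that state. So $\Delta_n^2\ge\min[n,\mu]$. On the other hand,
$$
\sum_{S,S'}E_{SS'}^*E_{SS'}=\binom\eta k\binom{N-\eta+k}kI\preceq\binom{2k}k\mu I.
$$
By (\ref{had}), $\Delta_n^2$ is of order $\min[n,\mu]$ for fixed $k$. The complexity is therefore $\widetilde\Theta(\min[\sqrt\mu/\varepsilon,\varepsilon^{-2}])$. This determines how much can be gained from particle-number symmetry, which is exploited in \cite{KWMY}.

\appendix
\section{Appendix: proofs}
\subsection{Proof of Proposition \ref{coherent}}\label{app:coh}
\paragraph{1$^o$. Random signs.} Let $\chi_j$ be independent random signs and $H_\chi=\sum_j\chi_jH_j$. We claim that
\begin{equation}\label{khin}
\bE|H_\chi^p\varphi|^2\le(4p)^p,\qquad p=1,2,\dots.
\end{equation}
This is a Khintchine-type inequality in the spirit of \cite{Buchholz}. We include a proof.

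Let $F=\sum_{|S|\le k}F_S\prod_{j\in S}\chi_j$ with $F_S\in\cK$. The coefficient of $H_\chi F$ at a set $S$ is
$$
\sum_{j\in S}H_jF_{S\setminus j}+\sum_{j\notin S}H_jF_{S\cup j}.
$$
By Cauchy--Schwarz and $\sum_jH_j^2\preceq I$, the squared norms of the first sums add up to at most $(k+1)\bE|F|^2$. The row operator $[H_1,\dots,H_J]$ is a contraction, so the squared norms of the second sums add up to at most $\sum_S|S||F_S|^2\le k\,\bE|F|^2$. Thus $\bE|H_\chi F|^2\le4(k+1)\bE|F|^2$. Induction on the degree gives (\ref{khin}).

\paragraph{2$^o$. An ideal experiment.} Let $\lambda=\lceil C_0\ln(mJ/\delta')\rceil$ with a large absolute constant $C_0$, and let $N=m^2\lambda$. Put
$$
\alpha_k=\binom{2N}{N+k}\binom{4N}{2N}^{-1/2},\quad|k|\le N,\qquad\alpha(y)=\prod_{j=1}^J\alpha_{y_j}.
$$
Then $\sum_k\alpha_k^2=1$. Consider the product state
$$
\Psi=\sum_{y\in\{-N,\dots,N\}^J}\alpha(y)e^{iy^Th}|y\ra.
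$$
Measure each register with the POVM $(2\pi)^{-1}|\theta\ra\la\theta|\,d\theta$, where $|\theta\ra=\sum_ke^{ik\theta}|k\ra$ and $\theta\in[-\pi,\pi)$. The outcomes are $h_j+\zeta_j$ modulo $2\pi$. The $\zeta_j\in[-\pi,\pi)$ are independent, with the even density
$$
\frac{2^{4N}}{2\pi\binom{4N}{2N}}\cos^{4N}(\zeta/2)\le\frac{4N+1}{2\pi}e^{-N\zeta^2/2}.
$$
Set $\xi_j=\zeta_j$ if $|\zeta_j|\le1/m$, and $\xi_j=0$ otherwise. Since $|h_j|\le1$, the vector of outcomes equals $h+\xi$ except with probability $J(4N+1)e^{-\lambda/2}$.

\paragraph{3$^o$. Implementation.} Let $H_y=\sum_jy_jH_j$, so that $y^Th=\la H_y\ra$. Let $\widetilde H_y$ be $H_y$ with its eigenvalues clipped to $[-\tau,\tau]$, where $\tau=4m\lambda^{3/2}$. Let $\widetilde\Psi$ be $\Psi$ with the phases $\la\widetilde H_y\ra$ in place of $\la H_y\ra$.

Draw $y$ with probability $\alpha(y)^2$. Hoeffding's inequality gives $\alpha_k^2\le(4N+1)e^{-2k^2/N}$. So $\|y\|_\infty\le m\lambda$ except with probability $J(4N+1)^2e^{-2\lambda}$.

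Condition on values $|y_j|\le m\lambda$. The signs of the $y_j$ are then independent and uniform. Applying (\ref{khin}) with $p=\lambda$ to the operators $|y_j|H_j/(m\lambda)$, we get
$$
\bE\la H_y-\widetilde H_y\ra^2\le\tau^{2-2\lambda}\,\bE|H_y^\lambda\varphi|^2\le\tau^{2-2\lambda}(4m^2\lambda^3)^\lambda=\tau^24^{-\lambda}.
$$
Consequently
$$
|\Psi-\widetilde\Psi|^2\le\tau^24^{-\lambda}+4J(4N+1)^2e^{-2\lambda}.
$$

The contraction $\sum_y|y\ra\la y|\otimes\widetilde H_y/\tau$ does not depend on $U$. Dilate it to a unitary and conjugate by the circuit that prepares $\varphi$. With two calls we obtain a unitary whose top-left block is $A={\rm Diag}\{\la\widetilde H_y\ra/\tau\}$.

We now use Hamiltonian simulation \cite{LC,GSLW}. If a unitary has a Hermitian top-left block $A$, then $O(\tau+\ln(1/\epsilon))$ controlled uses of it and of its inverse give a unitary whose top-left block is within $\epsilon$ of $e^{i\tau A}$. Take $\epsilon=e^{-\lambda}$ and apply this unitary to $\sum_y\alpha(y)|y\ra$. With $O(1)\tau$ calls we prepare $\widetilde\Psi$ up to an error $O(1)e^{-\lambda/2}$.

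Each error above is at most $e^{-\lambda/2}$ times a fixed polynomial in $m$, $J$ and $\lambda$. For $C_0$ large enough, their contributions to the total variation distance sum to at most $\delta'$. \qed

\subsection{Proof of Proposition \ref{sampling}}\label{app:samp}
Treat $\varphi^{\otimes m}$ as a single state, which costs $m$ calls. Let $Y_q^+$ and $R_q^+$ be the sums of the copies of $Y_q$ and $R_q$ acting on the $m$ tensor factors. Apply the theorem of \cite{JHL}, with accuracy $1/4$, to the spectral projectors
$$
\mathbf 1\{Y_q^+\le10K^2\},\qquad\mathbf 1\{R_q^+\le tK\},\quad t=-m,\dots,m.
$$
There are at most $M(2m+2)$ of them, which gives the stated number of calls. Assume that all estimates are accurate. Accept $q$ if the estimate for its first projector is at least $1/2$.

A measurement of $Y_q^+$ returns a sum of $m$ independent variables with values in $[0,K^2]$. This sum has mean $\nu=m\la Y_q\ra$ and variance at most $K^2\nu$. If $\nu\le K^2$, the first projector has expectation at least $0.9$ by Markov's inequality, so $q$ is accepted. If $\nu>40K^2$, its expectation is at most $K^2\nu/(3\nu/4)^2<0.05$ by Chebyshev's inequality, so $q$ is rejected.

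For an accepted $q$, the variance of $R_q^+$ is at most $m\la R_q^2\ra\le40K^2$. So $R_q^+$ lies within $20K$ of $m\la R_q\ra$ with probability at least $0.9$. Let $t_q$ be the least $t$ whose estimate is at least $1/2$. It exists because $R_q^+\preceq mKI$. Then $-20K\le t_qK-m\la R_q\ra\le21K$, and we set $\widehat r_q=t_qK/m$. \qed

\subsection{Proof of Lemma \ref{calculus}}\label{app:calc}
(i) We may assume $\Gamma,\Gamma'>0$. Let $\theta=\Gamma/(\Gamma+\Gamma')$. Use the operators $\sqrt\theta H_j$ and $\sqrt{1-\theta}H_j'$, divide the coefficients by the same factors, and add the residuals. The new value of $\Av|a_q|^2$ is at most $\Gamma^2/\theta+\Gamma'^2/(1-\theta)=(\Gamma+\Gamma')^2$.

(ii) We may assume $\bA\ne0$. Let $u_j$ be an orthonormal basis of $V$, and let $\sigma=|Q|^{1/2}\|\bA\|_\s$. Take
$$
H_j=\sigma^{-1}\sum_qu_{jq}A_q,\qquad a_{qj}=\sigma u_{jq},\qquad R_q=0.
$$
Then $\sum_jH_j^2=\sigma^{-2}\sum_qA_q^2\preceq I$ and $\Av|a_q|^2\le k\|\bA\|_\s^2$. Moreover, $\|A_q\|=\|\sum_ja_{qj}H_j\|\le|a_q|$.

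(iii) Let $\bA=(\Lin(z_q))_{q\in Q}$. Since $\Lin$ is real-linear, $\|P\bA\|_\s\le\|P\bA\|_\a=\|ZP\|_F$ for every orthogonal projector $P$ on $\R^Q$. Split $\R^Q$ along the right singular vectors of $Z$, into the blocks of indices $\{1\}$, $(2^{l-1},2^l]$ for $1\le l\le L$, and the rest. By regularity and (ii), each of the first $L+1$ blocks has cost at most $\sqrt2\gamma$. The rest has $\|\cdot\|_\a\le\gamma/\sqrt m$, so it can be taken as a residual, at cost $\gamma$. By (i), the total is at most $(\sqrt2(L+1)+1)\gamma\le4L\gamma$. \qed

\subsection{Proof of Proposition \ref{lower}}\label{app:low}
We hide a string of signs in a small rotation of the state, as in the tomography lower bounds of \cite{ACGN}. We then use a dimension count of the kind introduced in \cite{FGGS}.

\paragraph{1$^o$. A family of unitaries.} Let $\psi$ and $S$ attain the maximum in (\ref{Delta}), and let $s=|S|\le n$. Let $\lambda_1\ge\dots\ge\lambda_s>0$ be the eigenvalues of $\Sigma_S(\psi)$, with orthonormal eigenvectors $u_j$. Since $(s!)^{1/s}\ge s/e$, there is $J\le s$ with
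\begin{equation}\label{pick}
J\sqrt{\lambda_J/s}\ge\Delta_n/e.
\end{equation}
The vectors $v_q=(B_q-w_q)\psi$, $q\in S$, are orthogonal to $\psi$, and their real Gram matrix is $\Sigma_S(\psi)$. So the vectors $g_j=\lambda_j^{-1/2}\sum_qu_{jq}v_q$ lie in $\psi^\perp$ and are orthonormal over $\R$.

Fix a unitary $U_0$ with $U_0e_0=\psi$. Let $\beta=10^{-6}J/n$, and for $b\in\{\pm1\}^J$ put
$$
g_b=J^{-1/2}\sum_{j\le J}b_jg_j,\qquad G_b=g_b\psi^*-\psi g_b^*,\qquad U_b=e^{\beta G_b}U_0.
$$
The matrix $G_b$ is skew-Hermitian, has norm $1$ and is linear in $b$. The unitary $U_b$ prepares $\psi_b=\cos\beta\,\psi+\sin\beta\,g_b$.

\paragraph{2$^o$. An accurate estimate decodes $b$.} When we subtract the expectations in $\psi_b$ and $\psi_{-b}$, the terms quadratic in $g_b$ cancel. For $q\in S$ this leaves
$$
w_q(\psi_b)-w_q(\psi_{-b})=2\sin(2\beta)\,\ell_q(b),\qquad
\ell(b)=J^{-1/2}\sum_{j\le J}b_j\sqrt{\lambda_j}\,u_j.
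$$
If $b$ and $b'$ are at Hamming distance $d$, then
\begin{equation}\label{sep}
\|\ell(b)-\ell(b')\|_\infty\ge2\sqrt{d\lambda_J/(Js)}.
\end{equation}

Suppose that some $n$-call estimate has $\delta$-risk $r\le0.1\sin(2\beta)\sqrt{\lambda_J/s}$. Run it independently on $U_b$ and on $U_{-b}$. With probability at least $9/16$ this gives $\ell(b)$ within $r/\sin(2\beta)$ in the uniform norm. Let $\widehat b$ be the string whose $\ell(\widehat b)$ is nearest to the result. By (\ref{sep}), $\widehat b$ is then within Hamming distance $k_0=\lfloor J/100\rfloor$ of $b$.

\paragraph{3$^o$. Decoding is impossible.} Defer all measurements, and replace each call by a controlled $U$ and a controlled $U^{-1}$. Then $\widehat b$ is the outcome of a fixed measurement of a unit vector $\Psi_b$. This vector is obtained from a fixed one by isometries independent of $b$ and by at most $4n$ factors $\exp(\pm\beta G_b\otimes P)$, where $P$ is a projector on a control register.

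Expand $\Psi_b$ in powers of $\beta$. The term of order $k$ is a polynomial in $b$ of degree at most $k$, and its norm is at most $(4n\beta)^k/k!$. For $k>k_0$ we have $k>J/100$, so this norm is at most $(4e\cdot10^{-4})^k$. These terms sum to less than $0.002$.

Hence every $\Psi_b$ is within $0.002$ of one fixed subspace, of dimension at most $v=\sum_{k\le k_0}\binom Jk$. Let $\Pi$ be the projector onto this subspace. Let $\Xi_b$ be the measurement operator of the event that $\widehat b$ is within distance $k_0$ of $b$. Then $\sum_b\Xi_b\preceq vI$, so the average probability of success is
$$
2^{-J}\sum_b\la\Psi_b,\Xi_b\Psi_b\ra\le2^{-J}\sum_b\Tr(\Pi\Xi_b)+0.004\le2^{-J}v^2+0.004.
$$
For $J<100$ we have $v=1$, and for all $J$ the entropy bound gives $v\le2^{0.081J}$. In either case the right hand side is at most $0.504<9/16$, a contradiction.

So every $n$-call estimate has $\delta$-risk greater than $0.1\sin(2\beta)\sqrt{\lambda_J/s}$. By $\sin(2\beta)\ge\beta$ and (\ref{pick}), this is at least $10^{-7}\Delta_n/(en)\ge10^{-8}\Delta_n/n$. \qed

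\begin{thebibliography}{99}\small
\bibitem{Aaronson} S.~Aaronson. Shadow tomography of quantum states. STOC 2018.
\bibitem{Alexander} R.~Alexander. Geometric methods in the study of irregularities of distribution. \emph{Combinatorica} 10, 1990.
\bibitem{vA} J.~van Apeldoorn. Quantum probability oracles \& multidimensional amplitude estimation. TQC 2021.
\bibitem{ACGN} J.~van Apeldoorn, A.~Cornelissen, A.~Gily\'en, G.~Nannicini. Quantum tomography using state-preparation unitaries. SODA 2023; arXiv:2207.08800.
\bibitem{BHMT} G.~Brassard, P.~H\o yer, M.~Mosca, A.~Tapp. Quantum amplitude amplification and estimation. \emph{Contemp. Math.} 305, 2002.
\bibitem{Buchholz} A.~Buchholz. Operator Khintchine inequality in non-commutative probability. \emph{Math. Ann.} 319, 2001.
\bibitem{CGZ} S.~Chen, W.~Gong, S.~Zhou. Instance-optimal high-precision shadow tomography with few-copy measurements: a metrological approach. arXiv:2602.04952.
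\bibitem{CHJ} A.~Cornelissen, Y.~Hamoudi, S.~Jerbi. Near-optimal quantum algorithms for multivariate mean estimation. STOC 2022.
\bibitem{ENU} A.~Edmonds, A.~Nikolov, J.~Ullman. The power of factorization mechanisms in local and central differential privacy. STOC 2020.
\bibitem{FGGS} E.~Farhi, J.~Goldstone, S.~Gutmann, M.~Sipser. Bound on the number of functions that can be distinguished with $k$ quantum queries. \emph{Phys. Rev. A} 60, 1999.
\bibitem{Flanders} H.~Flanders. On spaces of linear transformations with bounded rank. \emph{J. London Math. Soc.} 37, 1962.
\bibitem{GAW} A.~Gily\'en, S.~Arunachalam, N.~Wiebe. Optimizing quantum optimization algorithms via faster quantum gradient computation. SODA 2019.
\bibitem{GSLW} A.~Gily\'en, Y.~Su, G.~H.~Low, N.~Wiebe. Quantum singular value transformation and beyond. STOC 2019.
\bibitem{GPSTW} S.~Grewal, A.~Pelecanos, J.~Spilecki, E.~Tang, J.~Wright. Pretty good shadow tomography. arXiv:2610.06781.
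\bibitem{Huggins} W.~Huggins, K.~Wan, J.~McClean, T.~O'Brien, N.~Wiebe, R.~Babbush. Nearly optimal quantum algorithm for estimating multiple expectation values. \emph{Phys. Rev. Lett.} 129, 2022; arXiv:2111.09283.
\bibitem{JHL} F.~G.~Jeronimo, Q.~Huang, L.~Liu. Dimension-free polylogarithmic quantum shadow tomography. arXiv:2608.06345.
\bibitem{Jordan} S.~Jordan. Fast quantum algorithm for numerical gradient estimation. \emph{Phys. Rev. Lett.} 95, 2005.
\bibitem{JN} A.~Juditsky, A.~Nemirovski. On polyhedral estimation of signals via indirect observations. arXiv:1803.06446.
\bibitem{KWMY} Y.~Koizumi, K.~Wada, W.~Mizukami, N.~Yoshioka. Faster quantum algorithm for multiple observables estimation in fermionic problems. arXiv:2505.00697.
\bibitem{LSV} L.~Lov\'asz, J.~Spencer, K.~Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.} 7, 1986.
\bibitem{LC} G.~H.~Low, I.~Chuang. Hamiltonian simulation by qubitization. \emph{Quantum} 3, 2019.
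\bibitem{Mat95} J.~Matou\v sek. Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.} 13, 1995.
\bibitem{Mat13} J.~Matou\v sek. The determinant bound for discrepancy is almost tight. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\bibitem{NTZ} A.~Nikolov, K.~Talwar, L.~Zhang. The geometry of differential privacy: the sparse and approximate cases. STOC 2013.
\bibitem{WYY} K.~Wada, N.~Yamamoto, N.~Yoshioka. Heisenberg-limited adaptive gradient estimation for multiple observables. arXiv:2406.03306.
\end{thebibliography}
\end{document}
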